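# The straight-line area of outerplanar and series-parallel graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove three results on planar straight-line grid drawings of $n$-vertex graphs.

1. Every outerplanar graph has an outerplanar drawing of area $O(n\log n)$. The best previous bound was $O(n2^{\sqrt{2\log n}}\sqrt{\log n})$.
2. Some series-parallel graphs require area $\Omega(n^{1.06})$. The best previous bound was $\Omega(n2^{\sqrt{\log n}})$.
3. Every series-parallel graph has a drawing of area $O(n^{2-\varepsilon})$, for an absolute constant $\varepsilon>0$. No subquadratic bound was known.

## 1. Introduction

A *drawing* is a crossing-free straight-line drawing with vertices at integer points. Its *width* and *height* count the grid columns and rows of its bounding box, and its *area* is their product. It is *outerplanar* if all vertices lie on the outer face. *Series-parallel* means treewidth at most two. Logarithms are binary.

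Every planar graph has a drawing of area $O(n^2)$ [8, 16], and this is optimal. A basic question is which subclasses admit less [10].

**Outerplanar graphs.** Biedl [3] achieved area $O(n\log n)$ when edges may bend. For straight edges, the first subquadratic bound was $O(n^{1.48})$, by Di Battista and Frati [9], who built on Chan's LR drawings of binary trees [6]. This application has been a main motivation for studying LR drawings [14]. However, Chan and Huang [7] showed that their worst-case width lies between $\Omega(n^{0.429})$ and $O(n^{0.437})$, so they cannot give near-linear area.

Frati [13] obtained area $O(dn\log n)$ for maximum degree $d$. The best general bound has been $O(n2^{\sqrt{2\log n}}\sqrt{\log n})$, by Frati, Patrignani and Roselli [14]; see [2] for a recent account. We match the bound known for drawings with bends.

**Theorem 1.** *Every $n$-vertex outerplanar graph has an outerplanar drawing of width at most $2n$ and height at most $8\log n+2$.*

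Height $\Omega(\log n)$ is necessary even for trees [11].

**Series-parallel graphs.** Biedl [3] achieved area $O(n^{3/2})$ with bends. For straight edges, the known bounds were the general $O(n^2)$ and Frati's $\Omega(n2^{\sqrt{\log n}})$ [12]. These left open every exponent in $[1,2]$. We exclude both endpoints.

**Theorem 2.** *There are $n$-vertex series-parallel graphs all of whose drawings, in any embedding, have area $\Omega(n^{193/182})$. Here $193/182>1.06$.*

**Theorem 3.** *There is a constant $\varepsilon>0$ such that every $n$-vertex series-parallel graph has a drawing of area $O(n^{2-\varepsilon})$.*

Our $\varepsilon$ is very small, and we do not optimize it. The three proofs are independent. Apart from standard facts, the only external result used is the following.

**Theorem A** (Frati [12]). *Every drawing of $K_{2,n}$ has width or height $\Omega(n)$.*

## 2. Notation

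A *rooted 2-tree* is built from a root edge by repeatedly adding a vertex $w$ adjacent to both ends of an existing edge $e=uv$. We call $w$ a *child* of $e$, and we call $uw$ and $wv$ *child edges* of $e$.

The *piece* of $e$ consists of $e$ and all its descendants. Its *size* $|e|$ is its number of edges. For a child $w$ of $uv$, put $|w|=|uw|+|wv|$.

Every series-parallel graph with $n\ge2$ vertices is a spanning subgraph of a 2-tree, which has $2n-3$ edges. Every outerplanar graph is a spanning subgraph of a maximal outerplanar graph. Rooted at an outer edge, the latter is a 2-tree in which each edge has at most one child. It suffices to draw these supergraphs.

## 3. Outerplanar graphs

We route a strip of triangles back and forth between the top and bottom of the drawing, so that the pieces on its two sides share the same rows. Similar routing of a path is used for ordered trees [1, 15]. Our horizontal invariant is close to the "$uv$-separated drawings" of [2]. The new ingredient is a way to turn the strip using only constantly many extra rows, whatever the degrees.

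### 3.1 Two invariants

A childless edge has *rank* $0$. An edge whose child edges have ranks $r_1,r_2$ has rank $\max(r_1,r_2)$ if $r_1\ne r_2$, and rank $r_1+1$ otherwise. A piece of rank $r$ has at least $2^r$ childless edges, so all ranks are at most $\log n$.

The *body* of $e=uv$ is its piece with $u$ and $v$ deleted. Suppose $e$ has a child $w$. The neighbours of $u$ and $v$ in the body form a path, the *rim* of $e$. The neighbours of $u$ come first, ending at $w$, and the neighbours of $v$ follow, starting at $w$. The edges from $u$ and $v$ to the rim are *spokes*.

The body is the union of the rim and the pieces of the rim edges. No rim edge is a descendant of another. Hence, if $e$ has rank at most $r$, at most one rim edge has rank $r$.

Call a drawing of a body *compact* if its width is at most twice its number of vertices. We prove two statements about every edge $e=uv$ of rank at most $r$.

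**(H$_r$)** The body has a compact drawing on at most $8r+1$ rows, with the rim in order on the top row and all other vertices lower.

**(V$_r$)** For every integer $L\ge8r+3$, the piece has a drawing with $v=(0,0)$, $u=(0,L)$, and its $m$ body vertices in $[1,2m]\times[1,L-1]$.

Both are trivial for childless edges, and so for $r=0$. Fix $r\ge1$ and assume (H$_{r-1}$) and (V$_{r-1}$).

Suppose a path whose edges have rank less than $r$ lies in order on row $t$. To *hang* the bodies of its edges, place their (H$_{r-1}$) drawings side by side, in the order and direction of the path, with their rims on row $t-1$. The spokes join two consecutive rows in consistent order. So they do not cross, **whatever the horizontal position of the bodies relative to the path**.

### 3.2 Turning the strip

Put $h=8r-1$.

**Lemma 4.** *Let $e$ have a child and rank at most $r$, and let $t\in\{h-2,h+1\}$. The body of $e$ has a compact drawing such that:*

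*(i) its rim $P$ lies on row $t$, in either prescribed direction, and all other vertices lie on rows $0,\dots,h$;*

*(ii) if $x^*$ is the largest $x$-coordinate on $P$, the quadrant $\{x\le x^*,\ y\ge t\}$ meets the drawing only in $P$.*

*Proof.* We use induction on $|e|$. If $P$ has no edge of rank $r$, hang the bodies of its edges.

Otherwise let $pp'$ be its edge of rank $r$, with $p$ before $p'$. Let $Q$ be the rim of $pp'$, with the neighbours of $p$ first. If $Q$ has no edge of rank $r$, put $Q$ on a row and hang the bodies of its edges. Then use this drawing for the body of $pp'$ when hanging bodies from $P$. The lowest row used is at least $t-2-8(r-1)\ge3$.

In the remaining case write $Q=Q^-,a,b,Q^+$, where $ab$ has rank $r$. Let $a^-$ be the last vertex of $Q^-$ and $b^+$ the first vertex of $Q^+$. Place the following blocks from left to right, in consecutive disjoint ranges of columns.

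1. The vertices of $P$ before $p$, on row $t$, and the hung bodies of the edges of $P$ before $pp'$.
2. The vertices of $Q^-$ other than $a^-$, on row $t-1$, and the hung bodies of the edges of $Q^-$.
3. The piece of $a^-a$, drawn by the mirror image of (V$_{r-1}$). Its last column contains $a^-$ on row $t-1$ and $a$ on row $0$.
4. The vertices $p,p'$, in two columns, on row $t$.
5. The piece of $bb^+$, drawn by (V$_{r-1}$). Its first column contains $b$ on row $1$ and $b^+$ on row $t-1$.
6. The vertices of $Q^+$ other than $b^+$, on row $t-1$, and the hung bodies of the edges of $Q^+$.
7. The vertices of $P$ after $p'$, on row $t$, and the hung bodies of the edges of $P$ after $pp'$.
8. Three empty columns.
9. The body of $ab$, drawn inductively with parameter $h-2$ and reflected by $y\mapsto h-y$. Its rim is then on row $2$. Direct it so that the neighbours of $b$ come first.

If $Q^-$ is empty, block 3 is just $a$. If $Q^+$ is empty, block 5 is just $b$. Both uses of (V$_{r-1}$) are valid because $t-2\ge8(r-1)+3$.

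Each block is crossing-free, so it remains to check the edges between blocks.

*Edges at $P$.* The path $P$ is alone on row $t$ within blocks 1–7. The long spokes from $p,p'$ to $a,b$ run between the columns of $a$ and $b$, above the edge $ab$. They do not cross one another, since $pb$ and $p'a$ are not both edges. They meet row $t-1$ in the gap between $Q^-$ and $Q^+$. Thus all spokes from $P$ meet rows $t$ and $t-1$ in consistent order.

*Edges at $Q^\pm$.* The paths $Q^-$ and $Q^+$ are alone on row $t-1$ within blocks 2–3 and 5–6. Spokes from $a^-$ into block 2 pass block 3 between rows $t-1$ and $t-2$. There, block 3 has only edges incident with $a^-$. The same argument applies to $b^+$.

*Spokes into block 9.* Apart from their ends, these lie below row $2$. There, blocks 5–7 have only edges incident with $b$. By (ii), the spokes avoid the rest of block 9. Translate so that $a=(0,0)$ and $b=(3,1)$. Block 9 has $x\ge7$, so the spokes from $a$ meet row $1$ to the right of $b$. Since the neighbours of $b$ come first on the rim, these spokes cross no edge at $b$.

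So the drawing is crossing-free. Property (i) holds by construction, and (ii) holds because block 9 is to the right of $P$. The four vertices $a,p,p',b$ pay for their own four columns and the three empty ones, so the drawing is compact. ∎

Taking $t=h+1$ proves (H$_r$).

To prove (V$_r$), let $w$ be the child of $uv$. By symmetry, assume that $uw$ has rank less than $r$. Let $w=p_0,p_1,\dots,p_k$ be the path of neighbours of $u$ in the piece of $uw$. That piece consists of the edges $up_j$ and the pieces of the edges $p_jp_{j+1}$.

Put $w=(1,1)$. If $k\ge1$, put $p_1=(1,L-1)$ and draw the piece of $wp_1$ by (V$_{r-1}$). To its right, put $p_2,\dots,p_k$ on row $L-1$, and hang the bodies of the edges of the path $p_1,\dots,p_k$.

Then leave one empty column and place the (H$_r$) drawing of the body of $vw$ upside down, with its rim on row $2$ and the neighbours of $w$ first. It reaches at most row $8r+2\le L-1$.

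The edge $uw$ lies between columns $0$ and $1$, and the edges $up_j$ with $j\ge1$ lie between rows $L$ and $L-1$. The spokes from $v$ end at $x\ge3$, so they pass below $w$. The other checks are those made for blocks 5, 6 and 9. The vertex $w$ pays for the empty column. This proves (V$_r$).

### 3.3 Proof of Theorem 1

Apply (H$_r$) to the root edge, where $r\le\log n$ is its rank, and put its two ends on a new top row. This gives the stated dimensions.

It remains to check outerplanarity. In the construction, the two triangles at each inner edge lie on opposite sides of it:

- At a horizontal edge, or an edge in the role of $ab$ or $vw$, one triangle is above its line and one is below.
- At the vertical base of a (V) drawing, one is to the left and one is to the right.
- Every other edge is a spoke or an edge $up_j$. Around their common endpoint, the base edge and these edges appear in their combinatorial order, with consecutive angles less than $\pi$.

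Hence all triangles are consistently oriented. Their oriented boundaries sum to the outer cycle of the graph, which is drawn as a simple polygon. Counting winding numbers shows that they tile its interior. So every vertex is on the outer face. ∎

## 4. A polynomial lower bound

Let $d=2^{12}$. Let $F_0$ be a single edge. Let $F_j$ be the rooted 2-tree whose root has $d$ children and whose $2d$ child edges each have piece $F_{j-1}$. It has $\Theta(2^{13j})$ vertices. Similar recursive families are used in [5, 12].

We track area and horizontal length together. If nested triangles on an edge grow slowly in area, horizontal lengths nearly halve at the next level. If they grow quickly, area is wasted.

In a drawing, for an edge $e=ab$ with children, let $R(e)$ be the union of the triangles $abw$ over its children $w$. Define
$$A(e)=\operatorname{area}R(e),\qquad \psi(e)=\max_w\bigl(|x_a-x_w|+|x_w-x_b|\bigr).$$

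**Lemma 5.** *For $j\ge1$, in every drawing of $F_j$ the root $e$ satisfies*
$$A(e)\,\psi(e)^{13}\ge\tfrac12\cdot2^{24(j-1)}.$$

*Proof.* For $j=1$, nondegeneracy of grid triangles gives $A(e)\ge1/2$ and $\psi(e)\ge1$.

Let $j\ge2$, and write $e=ab$, $A=A(e)$ and $\psi=\psi(e)$. Let $L$ be the bound for $j-1$, which holds for every child edge. Suppose for a contradiction that $A\psi^{13}<2^{24}L$.

Two triangles of a drawn graph are either nested or interior-disjoint. So the children on one side of the line $ab$ can be numbered $w_1,\dots,w_k$ such that the triangles $T_i=abw_i$ satisfy $T_1\subset\dots\subset T_k$. Let $\tau_i$ be the area of $T_i$. Any two points of $T_i$ differ in $x$-coordinate by at most $\psi$. Everything below applies to both sides of $ab$.

**Step 1: areas.** Let $i<k$ and $f\in\{aw_i,w_ib\}$. Since $w_i$ is interior to $T_{i+1}$, so are the children of $f$. Thus $R(f)\subset T_{i+1}$ and $\psi(f)\le2\psi$.

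These regions $R(f)$ have pairwise disjoint interiors. Indeed, let $z$ be a child of $aw_i$. The triangle $aw_iz$ does not contain $b$, which is a corner of $T_{i+1}$. It therefore contains no other child of $e$, as each is adjacent to $b$. So it contains no triangle based on a different child edge of $e$. The case $f=w_ib$ is symmetric.

Each such $f$ has $A(f)\ge L/(2\psi)^{13}$. If $k\ge2$, this gives $\tau_2\ge2L/(2\psi)^{13}$. Since $\tau_k\le A$,
$$\tau_k/\tau_2<2^{36}.\tag{1}$$

**Step 2: lengths.** Call $w_i$ *good* if $3\le i\le k-1$. We claim that a good child satisfies
$$\psi(aw_i)+\psi(w_ib)\le\psi\cdot(\tau_{i+1}/\tau_{i-1})^4.\tag{2}$$

Put $\eta=\tau_{i+1}/\tau_{i-1}-1$. Let $z$ be a child of $aw_i$, with barycentric coordinates $(z_a,z_b,z_w)$ relative to $a,b,w_i$. Note that $z_b\neq0$. We show that $z$ is within horizontal distance $\eta\psi$ of some point of the segment $aw_i$.

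Suppose $z_b<0$. The coordinates of $w_{i+1}$ are $(-\alpha,-\beta,1+\alpha+\beta)$, where $\alpha,\beta>0$ and $\alpha+\beta=\tau_{i+1}/\tau_i-1\le\eta$. Since $z\in T_{i+1}$, its negative coordinates have total absolute value $\nu\le\eta$. Separating positive and negative coordinates gives $z=z^++\nu(z^+-z^-)$, with $z^+$ on the segment $aw_i$ and $z^-\in T_i$. Hence $|x_z-x_{z^+}|\le\eta\psi$.

Suppose $z_b>0$. Then the triangles $aw_iz$ and $T_i$ are nested. The first does not contain $b$, so $z\in T_i$. Also $z\notin T_{i-1}$, because $z$ is adjacent to $w_i$. The edge $az$ therefore leaves $a$ between $aw_{i-1}$ and $aw_i$. So $z_b/z_w$ is at most the corresponding ratio for $w_{i-1}$. The last coordinate of $w_{i-1}$ is $\tau_{i-1}/\tau_i$, whence
$$z_b\le z_b/z_w\le\tau_i/\tau_{i-1}-1\le\eta.$$
Moving the weight $z_b$ from $b$ to $a$ takes $z$ to the segment $aw_i$ and changes its $x$-coordinate by at most $\eta\psi$.

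It follows that $\psi(aw_i)\le|x_a-x_{w_i}|+2\eta\psi$, and symmetrically for $w_ib$. The sum is at most $(1+4\eta)\psi\le(1+\eta)^4\psi$. This proves (2).

**Step 3: averaging.** There are $K\ge d-6=4090$ good children in total. The product of their ratios $\tau_{i+1}/\tau_{i-1}$ telescopes on each side. By (1), it is at most $2^{72}$ per side, and so at most $2^{144}$ overall.

Consider the $2K$ child edges of $e$ at good children. By (2) and the AM–GM inequality, the geometric mean of their values $\psi(f)$ is at most $(\psi/2)\,2^{576/K}$. By disjointness, the geometric mean of their values $A(f)$ is at most $A/(2K)$. Each has $A(f)\psi(f)^{13}\ge L$. Therefore
$$A\psi^{13}\ge2K\cdot2^{13-7488/K}L\ge8180\cdot2^{11.16}L>2^{24}L,$$
a contradiction. ∎

*Proof of Theorem 2.* For large $n$, take the largest $F_j$ with at most $n/2$ vertices. Add children to its root until there are $n$ vertices.

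Consider a drawing of width $W$ and height $H$. Exchanging the axes if necessary, Theorem A gives $H=\Omega(n)$. Lemma 5, applied to the copy of $F_j$, gives $WH(2W)^{13}=\Omega(n^{24/13})$. Hence
$$(WH)^{14}=W^{14}H\cdot H^{13}=\Omega(n^{24/13+13})=\Omega(n^{193/13}).\qquad∎$$

## 5. A subquadratic upper bound

We first give two ways to draw a piece of size $m$. One uses $O(m)$ space in each direction. The other uses width $O(m^\gamma)$, where $\gamma<1$, and polynomial height.

We then subdivide a large triangle so that small pieces receive area proportional to their size. Each small piece's triangle is either wide enough for the first method or tall enough for the second.

We write $a\gtrsim b$ if $a\ge cb$ for a constant $c>0$ independent of the graph.

### 5.1 Frames

The *span* of a segment and the *extent* $X$ of a triangle are the lengths of their projections onto the $x$-axis. The *thickness* $Y$ of a triangle is the length of its longest vertical chord. The triangle's area is $XY/2$.

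A *frame* for an edge $uv$, already placed at grid points, is any triangle $uvz$. Its *span* is the span of $uv$. The piece *fits* if it can be drawn with all its other vertices in the interior of the frame.

The frames assigned in each construction below have disjoint interiors that avoid everything already drawn. So it suffices to fit each piece in its own frame. We use two elementary facts.

**(F1)** Suppose a side of a triangle has span $\sigma>0$. At a point of that side at horizontal distance at least $\delta\sigma$ from both its ends, the vertical chord has length at least $\delta Y$. Indeed, chord length is concave in $x$ and is largest at the middle corner, whose $x$-coordinate lies in the range of every side.

**(F2)** If the interior vertices of a triangulated triangle are moved so that every face keeps its orientation, the result is again a triangulation. This is the standard winding-number argument.

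The next proof uses the subdivision that realizes prescribed face areas in planar 3-trees [4].

**Lemma 6.** *There is a constant $C_0$ such that a piece of size $m$ fits in every frame with $X,Y\ge C_0m$.*

*Proof.* In the frame $uvz$, place a child $w$ so that the triangles $uwz$, $wvz$ and $uvw$ have areas in the ratio $|uw|:|wv|:(m-|w|)$. Recurse in all three, using the last for $uv$ and its other children. This yields a triangulation with real coordinates that contains the piece and has $m$ faces of equal area.

Apply the map $(x,y)\mapsto(x/X,(y-\mu x)/Y)$, where $\mu$ is the slope of a side of largest span. The frame now lies in a unit square, and each face has area $1/(2m)$. Every point is within $1/(C_0m)$, in each coordinate, of the image of a grid point.

Rounding the interior vertices to such points changes each signed area by $O(1/(C_0m))$. For large $C_0$, (F2) applies. ∎

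### 5.2 Spines

A *spine* is a sequence $e_0,\dots,e_k$ in which each $e_j$ is a child edge of $e_{j-1}$. Let $t_j$ be the triangle with sides $e_{j-1}$ and $e_j$, and let $f_j$ be its third side. Its *weight* is $\omega_j=|e_{j-1}|-|e_j|$.

The triangle $t_j$ is responsible for two pieces, each of size at most $\omega_j$:

- the piece of $f_j$;
- the *residual piece* of $e_{j-1}$, formed by $e_{j-1}$, its children that are not corners of $t_j$, and their descendants.

Once $t_j$ is drawn, we give both pieces the frames whose third corner is its centroid. Each frame has one third of the area of $t_j$, and hence at least one third of its thickness.

Call the ends of $e_0$ *left* and *right*. Each new spine vertex inherits the side of the vertex it replaces. Thus $e_j$ joins opposite sides, while $f_j$ stays on one side.

The *pivot* of $t_j$ is the common end of $e_{j-1}$ and $e_j$. A *fan* is a maximal run of triangles with the same pivot. Let $c_1,\dots,c_{l-1}$ be the successive pivots, and define $c_0,c_l$ by $e_0=c_0c_1$ and $e_k=c_{l-1}c_l$.

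The *centres* $c_0,\dots,c_l$ alternate sides. Fan $i$ turns the edge $c_ic_{i-1}$ into $c_ic_{i+1}$, and we will draw it inside the triangle $T_i=c_{i-1}c_ic_{i+1}$. Let $N_i$ be its total weight.

**Lemma 7.** *Fix $\delta\in(0,1/2]$. Let $\Delta$ be a triangle of extent $X$ and thickness $Y\ge DN$, where $D\ge16/\delta^2$. The following can be drawn in $\Delta$, with all new vertices at interior grid points. Implied constants depend only on $\delta$.*

*(a) (Children.) Let $\Delta$ be a frame for $uv$, of span $\sigma>0$. Take a column between $u$ and $v$, at distance at least $\delta\sigma$ from both. Children of $uv$ of total size at most $N$ can be placed on it so that both edges of each child $w$ get frames of thickness $\gtrsim D|w|$.*

*(b) (Centres.) Let $\Delta$ be a frame for $uv$, of span $\sigma$. Take columns $x_u<\xi_1<\xi_2<\xi_3<\xi_4<x_v$ with all five gaps at least $\delta\sigma$. For a spine from $uv$ of weight at most $N$, the new left centres can be placed alternately on $\xi_1,\xi_2$, and the new right centres alternately on $\xi_3,\xi_4$. Their vertical distances from the line $uv$ increase and are less than $DN$. The $T_i$ have disjoint interiors, extent at least $\delta\sigma$, and thickness $\gtrsim DN_i$.*

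*(c) (Fan.) Let $\Delta=cab$ have grid corners. Take two columns between $c$ and $b$, at distance at least $\delta X$ from both. A fan from $ca$ to $cb$ of weight at most $N$ can be drawn with its new vertices alternating between these columns. Each of its triangles $t_j$ has extent $\gtrsim X$ and thickness $\gtrsim D\omega_j$.*

*Proof.* (a) By (F1), the column has a chord of length at least $\delta DN$. Place the children $w_1,w_2,\dots$, followed by one auxiliary point, along it. Start at the first interior grid point from $uv$, and leave a gap of $\lceil\delta D|w_i|/4\rceil$ after $w_i$. These points fit on the chord. Use the frames $uw_iw_{i+1}$ and $vw_iw_{i+1}$.

(b) Measure height vertically from the line $uv$, into $\Delta$. On its assigned column, put $c_{i+1}$ higher than $c_i$ by between $\delta DN_i/2$ and $\delta DN_i/2+1$. All heights are less than $\delta DN$, so the new centres are interior by (F1).

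The left and right chains are monotone in height and horizontally separated. The edges $c_ic_{i+1}$ occupy consecutive ranges of heights. Hence the $T_i$ have disjoint interiors.

The chord of $T_i$ through $c_i$ parallel to $uv$ has span at least $\delta\sigma$. So $T_i$ has area at least $\delta^2\sigma DN_i/4$. Its extent is at most $\sigma$, which gives the thickness bound.

(c) A fan with one triangle is $\Delta$ itself. Otherwise let its vertices other than $c$ be $a=r_0,r_1,\dots,r_k=b$, so that $t_j=cr_{j-1}r_j$.

Measure height vertically from the line $cb$, into $\Delta$. Define the *slope* of a point as its height divided by its horizontal distance from $c$. For $0<j<k$, put $r_j$ at the grid point of its column whose slope is nearest to
$$\frac{\delta D}{4X}\sum_{i>j}\omega_i .$$
The error is at most $1/(\delta X)\le\delta D/(16X)$. So for $j\ge2$, the slope of $r_{j-1}$ exceeds that of $r_j$ by at least $\delta D\omega_j/(8X)$. Both points are at horizontal distance at least $\delta X$ from $c$. Hence $t_j$ has area $\gtrsim XD\omega_j$.

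The new heights are positive and at most $\delta Y/2$. By (F1), each new vertex lies in the half of its vertical chord nearer to $cb$. The foot of that chord has barycentric $b$-coordinate at least $\delta$, so $r_1$ has $b$-coordinate at least $\delta/2$. Thus $t_1$ has at least a $\delta/2$ fraction of the area of $\Delta$.

The vertices occur in angular order around $c$, so there are no crossings. Every $t_j$ has extent between $\delta X$ and $X$, which gives the claimed bounds. ∎

### 5.3 Sublinear width and polynomial height

The width recursion in the next lemma is in the spirit of the one for LR drawings [6, 7].

**Lemma 8.** *There are constants $\gamma\in(1/2,1)$, $B\ge1$ and $C_1$ such that a piece of size $m$ fits in every frame of span $\sigma\ge C_1m^\gamma$ and thickness at least $m^B$.*

*Proof.* Put $\delta=2^{-16}$ and $C_1=2^{16}$. Choose $\gamma<1$ so close to $1$ that
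$$10^{1-\gamma}(1-2^{-10})^\gamma\le1-2^{-11}.$$
We use induction on $m$. The case $m=1$ is trivial.

Follow a spine from the root $uv$, where $x_u<x_v$, always taking a largest child edge, until reaching a childless edge. Call all other child edges of spine edges *light*. Each has size at most $m/2$.

Any ten or fewer light edges have total size at most $(1-2^{-10})m$. To see this, remove the edges of their pieces in order along the spine. When a light child edge of $e_{j-1}$ is removed, the piece of $e_j$ is untouched and at least as large. So each removal takes at most half of what remains.

Assign vertices to eleven columns, numbered $0,\dots,10$ from left to right, whose spacing we choose afterwards.

| Columns | Vertices |
|---|---|
| 0 and 10 | $u$ and $v$ |
| 1, 2 alternately | other left centres |
| 3, 4 alternately | remaining left spine vertices |
| 5 | children of spine edges that are not on the spine |
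| 6, 7 alternately | remaining right spine vertices |
| 8, 9 alternately | other right centres |

Every light edge joins two different columns. Assign it to one of the ten gaps that it crosses. Let $m_i$ be the largest size assigned to gap $i$, or $0$ if there is none. By concavity,
$$\sum_i C_1m_i^\gamma\le C_1\,10^{1-\gamma}(1-2^{-10})^\gamma m^\gamma\le(1-2^{-11})\sigma.$$
Also $10(\delta\sigma+1)\le20\delta\sigma<2^{-11}\sigma$. So we can choose integer gaps summing to $\sigma$, with gap $i$ at least $C_1m_i^\gamma+\delta\sigma$. Every light edge $f$ then has span at least $C_1|f|^\gamma$.

Apply Lemma 7(b) with $N=m$ and $D=m^{B-1}$. Then apply (c) to each fan, and (a) to each residual piece. Each stage loses only a constant factor in $D$, independent of $B$. Since $m\ge2$, all applications are valid for large $B$.

Each light edge $f$ receives a frame of thickness at least
$$c\,m^{B-1}|f|\ge c\,2^{B-1}|f|^B,$$
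where $c>0$ is independent of $B$. For large $B$ this is at least $|f|^B$, so induction applies. ∎

### 5.4 Distributing the area

Let $n$ be sufficiently large, and put
$$\lambda=\log n,\qquad s=n^{1/(2B+4)},\qquad g=\lambda s^\gamma,$$
$$W=\lceil\lambda ng/s\rceil,\qquad H=\lceil4000\lambda n\rceil,\qquad U=\lambda W.$$
Then $g\le W\le n$, $U\ge n/s$, and $s^3\le s^{B+2}=\sqrt n$. All frames below lie in the box $[0,W]\times[0,H]$.

**Finishing rule.** *A piece of size $m\le s$ fits in a frame of span $\gtrsim g$, thickness $\gtrsim\lambda m$ and area $\gtrsim\sqrt n$.*

If the extent is at least $C_0s$, this follows from Lemma 6. Otherwise the thickness is $\gtrsim s^{B+1}$, and Lemma 8 applies. Since extents are at most $W$, it suffices in particular to have span $\gtrsim g$ and area $\gtrsim Um$.

**Nudging.** Given a point and at most seven columns, we can move the point to a grid point at distance at least $g$ from each of those columns. A move of $O(g)$ horizontally and at most $1$ vertically suffices. It changes the area of any triangle in the box by
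$$O(gH+W)=O(\lambda ng)=o(Us).$$

For $m>s$, define $\varphi(m)=1000\,U(m-s/2)$.

**Proposition 9.** *A piece of size $m>s$ fits in every frame $\Delta=uvz$ in the box that has span $\sigma\ge g$ and area at least $\varphi(m)$.*

*Proof.* We use induction on $m$. Inductive calls will meet these exact hypotheses, so implied constants do not accumulate.

Assume $x_u<x_v$. The area is at least $500Um$, so $Y\ge1000\lambda m$. If $X\ge C_0m$, Lemma 6 finishes the proof. We may therefore assume $X<C_0m$, which gives $Y\gtrsim U$.

Take a spine $e_0=uv,\dots,e_k$ that is maximal subject to $|e_k|\ge m-s$. Its weight is at most $s$, and every child edge of $e_k$ has size less than $m-s$.

**Step 1: draw everything outside the piece of $e_k$, using area at most $5Us$.** If $k=0$, there is nothing to do.

Otherwise use affine coordinates $(\alpha,\beta)$ in which $u=(0,0)$, $v=(1,0)$ and $z=(0,1)$. Put
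$$\rho=\frac{Us}{\operatorname{area}\Delta}\le\frac1{500},\qquad h=\frac1{100}\min\Bigl(Y,\frac{Us}{\sigma}\Bigr).$$
Then $h\gtrsim\lambda s$ and $\sigma h\gtrsim U$.

Place $c_2,\dots,c_{l-2}$, if there are any, by Lemma 7(b). Use $\delta=1/10$, $N=s$, $D=h/s$, and the columns nearest to $x_u+i\sigma/5$ for $i=1,\dots,4$. Call these centres, together with $u$ and $v$, *low*.

A vertical move of length $h$ changes $\alpha$ by at most $1/100$, because $h\le Y/100$. It changes $\beta$ by $h\sigma/(2\operatorname{area}\Delta)\le\rho/200$. Thus low centres have $\beta\le\rho/200$. The left ones have $\alpha\le0.42$, and the right ones have $\alpha\ge0.58$.

The remaining one or two centres are ends of $e_k$; call them *high*. Put a high left centre at $(\rho,\rho)$ and a high right centre at $(1-2\rho,\rho)$. Nudge them away from the four columns, the columns of $u$ and $v$, and each other. Their affine coordinates are ratios of areas, so they change by $o(\rho)$. In particular, the high centres remain inside $\Delta$.

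If $l=2$, the only triangle $T_1$ has area $\gtrsim\rho\operatorname{area}\Delta=Us$.

If $l\ge3$, the heights increase up to $c_{l-1}$, and the two sides are separated in $\alpha$. As in Lemma 7(b), the triangles $T_1,\dots,T_{l-2}$ have disjoint interiors, and $T_{l-2}$ has area $\gtrsim Us$. The line of $e_k$ has $\beta=(1+o(1))\rho$ throughout $\Delta$. So $T_{l-1}$ also has area $\gtrsim Us$. It lies no lower than $c_{l-2}$, and on the opposite side of $c_{l-2}c_{l-1}$ from $T_{l-2}$. Hence it overlaps no earlier triangle.

In all cases, each $T_i$ has thickness $\gtrsim\lambda N_i$, area $\gtrsim U/s$, and three sides of span $\gtrsim g$.

To draw fan $i$, name the corners of $T_i$ as $c,a,b$, where $c$ is the pivot and $b$ is horizontally farthest from it. Let $X_i$ and $Y_i$ be the extent and thickness of $T_i$. The span of $cb$ is at least $X_i/2$. So we can choose two columns between $c$ and $b$, at distance at least $X_i/20$ from all three corners and from each other. Apply Lemma 7(c) with $\delta=1/20$, $N=N_i$ and $D=Y_i/N_i$, reversing the fan if necessary.

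Each $t_j$ now has sides of span $\gtrsim g$, thickness $\gtrsim\lambda\omega_j$, and area $\gtrsim U/s^2\ge\sqrt n$. Both of its pieces fit by the finishing rule.

The triangle with base $e_k$ and apex $z$ is still empty, and its span is at least $g$. Before nudging, its area was at least $(1-3\rho)(1-\rho)\operatorname{area}\Delta$. Its area is therefore at least $\operatorname{area}\Delta-5Us$.

**Step 2: place the big children of $e_k=u'v'$.** Call a child edge of $e_k$ *large* if its size exceeds $s$. Call a child *big* if one of its two edges is large.

Let the large edges have sizes $m_1,\dots,m_\ell$, and let $M$ be the total size of the children that are not big. We claim that
$$\varphi(m)-5Us\ \ge\ \sum_i\varphi(m_i)+4\ell Us+U(M+s).\tag{3}$$
With $m'=m-\sum_i m_i\ge M$, this says
$$1000\bigl(m'+(\ell-1)s/2\bigr)\ge M+(4\ell+6)s.$$
For $\ell\ge2$ this is immediate. For $\ell\le1$ it follows from $m'>s$, which holds by hypothesis if $\ell=0$ and by maximality of the spine if $\ell=1$.

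Treat the big children one at a time. In the current frame $u'v'z'$, place the child $w$ so that the frames $u'wz'$ and $wv'z'$ have prescribed areas. Prescribe $\varphi(|f|)+Us$ for a large edge $f$, and $2Us$ for an edge that is not large. Nudge $w$ away from the columns of $u'$ and $v'$, and continue in the triangle $u'v'w$.

Each child consumes at most $4Us$ beyond the $\varphi$-values of its large edges. So by (3), all placements are possible, and a frame of area at least $U(M+s)$ remains. The pieces of large edges fit by induction. The other pieces at big children fit by the finishing rule.

**Step 3: place the remaining children.** Both edges of each such child have size at most $s$. Call the child *medium* if $|w|>s^\gamma$, and *tiny* otherwise.

Let $X'\ge g$ be the extent of the remaining frame. The points whose barycentric coordinates are all at least $1/6$ form a triangle of extent $X'/2$. Choose one such point $q$ at horizontal distance at least $X'/10$ from both $u'$ and $v'$.

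Take the last twentieth of the segment from the midpoint of $u'v'$ to $q$. Cut it into intervals with lengths proportional to the sizes of the medium children. Put each medium child at the end of its interval nearer to $u'v'$, and use the other end as the third corner of both its frames. These frames have span at least $X'/20$ and area $\gtrsim U|w|$.

Round the medium children to nearest grid points. Areas change by $O(H)=o(Us^\gamma)$, because
$$Us^\gamma\ge\lambda^3ns^{2\gamma-1}\ge\lambda^3n.$$
By (F2), the subdivision of $u'v'q$ remains valid. The finishing rule applies to the pieces at all medium children.

The innermost triangle on $u'v'$ is the whole remaining frame if there are no medium children. In either case it has area $\gtrsim U(M+s)$, and hence thickness $\gtrsim\lambda(M+s)$. Place the tiny children in it by Lemma 7(a), with $\delta=1/3$. Their frames have extent at least $g/3\ge C_0s^\gamma$ and thickness $\gtrsim\lambda|w|$. Lemma 6 completes the drawing. ∎

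*Proof of Theorem 3.* Put the root edge from $(0,0)$ to $(W,0)$, and take $(0,H)$ as the third corner of its frame. The area is at least $2000Un\ge\varphi(2n-3)$, so Proposition 9 applies. The drawing has area
$$O(WH)=O\bigl(n^{2-(1-\gamma)/(2B+4)}\log^3n\bigr).$$
Any positive $\varepsilon<(1-\gamma)/(2B+4)$ works. ∎

## 6. Open problems

For outerplanar graphs, the remaining gap is between $\Omega(n)$ and $O(n\log n)$. For series-parallel graphs, the worst-case area now lies between $\Omega(n^{1.06})$ and $O(n^{2-\varepsilon})$, and its exact growth rate remains open. We have not addressed the exact exponent for LR drawings.
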